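# Wannier bases for non-periodic insulators: existence in dimension three and the exact localization threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every gapped time-reversal invariant insulator in dimension $d\le3$ has an orthonormal basis of uniformly exponentially localized Wannier functions. No periodicity or weak disorder is assumed. For real Hamiltonians the functions can be chosen real. In every dimension we identify the complete obstruction to such a basis. We also settle the localization dichotomy conjecture in the continuum. Its equivalence between exponential localization and vanishing Chern marker is true. Its second-moment clause is false, and we replace it by an exact summability test.

## 1. Introduction

### 1.1 Setting

Write $|x|$ for the maximum norm. A *cell space* is a separable Hilbert space $\mathcal H=\bigoplus_{x\in\mathbb Z^d}\mathcal H_x$ with a complex conjugation $\mathcal C$ preserving each cell $\mathcal H_x$. The main examples are $\ell^2(\mathbb Z^d;\mathbb C^n)$, and $L^2(\mathbb R^d;\mathbb C^n)$ cut into unit cubes. Let $\chi_S$ be the projection onto $\mathcal H_S=\bigoplus_{x\in S}\mathcal H_x$. Put $T_{xy}=\chi_xT\chi_y$ and $\bar T=\mathcal CT\mathcal C$.

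An orthogonal projection $P$ is *insulating* if, for some $C,\beta>0$,
$$\|P_{xy}\|\le Ce^{-\beta|x-y|},\qquad \sup_x\operatorname{Tr}P_{xx}<\infty. \tag{1}$$
This includes every projection with an exponentially decaying integral kernel. We say that $P$ *fills space* if $\inf_x\sum_{|y-x|\le r}\operatorname{Tr}P_{yy}>0$ for some $r$.

A *Wannier basis* is an orthonormal basis $(w_j)$ of $\operatorname{Ran}P$ with centres $\gamma_j\in\mathbb Z^d$, each point being used a bounded number of times. It is *$G$-localized* if
$$\sup_j\sum_xG(|x-\gamma_j|)\,\|\chi_xw_j\|^2<\infty .$$
It is *exponentially localized* if this holds with $G(r)=e^{\alpha r}$ for some $\alpha>0$, and *$s$-localized* if it holds with $G(r)=(1+r)^{2s}$.

A bounded operator $T$ between cell spaces has *range $r$* if $T_{xy}=0$ for $|x-y|>r$. It is *local* if it is a norm limit of operators of finite range. We write $P\sim Q$ if $V^*V=P$ and $VV^*=Q$ for some local $V$.

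For $d\ge2$, let $X_1,X_2$ be the first two position operators and let $\chi_L=\chi_{[-L,L)^d}$. Put
$$c_L(P)=\frac{2\pi i}{(2L)^d}\operatorname{Tr}\big(\chi_LP\,[[X_1,P],[X_2,P]]\,P\chi_L\big).$$
For $d=2$ the *Chern marker* is $\operatorname{Ch}(P)=\lim_{L\to\infty}c_L(P)$.

### 1.2 Previous results

For periodic time-reversal invariant systems with $d\le3$, exponentially localized Wannier bases exist by Panati and Brouder et al. [1], following Kohn, Nenciu and Helffer–Sjöstrand. Real-valued ones were constructed in [2]. Monaco, Panati, Pisante and Teufel [3] showed that a periodic Wannier basis with finite second moment exists only if the Chern numbers vanish.

The non-periodic problem goes back to Kohn–Onffroy and Kivelson [4]. Nenciu and Nenciu [5] proved existence for $d=1$, and for certain perturbations of periodic systems. Lu, Stubbs and Watson [6] treated higher dimensions under additional gap hypotheses on projected position operators.

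For $P$ on $L^2(\mathbb R^2)$, the *localization dichotomy conjecture* of Marcelli, Monaco, Moscolari and Panati ([7]; we follow the statement in [8]) asserts the equivalence of:

- (a) $P$ has an exponentially localized Wannier basis;
- (b) $P$ has a $1$-localized Wannier basis;
- (c) $\operatorname{Ch}(P)$ exists and is zero.

An $s$-localized basis was shown to imply (c) for $s>4$ in [7] and for $s>1$ by Lu and Stubbs [8]. Both papers leave $s=1$ open. It implies (a) for $s>5/2$ [9]. In dimension $d$, Rossi and Panati [10], extending Ludewig and Thiang [11], showed that $s>d/2$ implies triviality in the K-theory of the Roe algebra.

Most recently, Bols [12] proved (a)⇔(c) on the lattice $\ell^2(\mathbb Z^2;\mathbb C^n)$. To our knowledge no general existence theorem was known for $d=3$.

### 1.3 New results

**Theorem A.** *Let $d\le3$ and let $P$ be insulating. Then $P$ has an exponentially localized Wannier basis if and only if $P\sim\bar P$. In particular it has one if it commutes with an antiunitary operator preserving each cell. If $P=\bar P$, the basis can be chosen real.*

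This covers both bosonic and fermionic time reversal. In the fermionic case the basis need not consist of Kramers pairs.

**Corollary.** *Let $H=-\Delta+V$ on $\mathbb R^d$, $d\le3$, with $V$ real and uniformly locally square integrable. The spectral subspace of any compact isolated part of $\sigma(H)$ has a Wannier basis of real functions with $|w_j(x)|\le Ce^{-\alpha|x-\gamma_j|}$, where $C,\alpha>0$ do not depend on $j$.*

**Theorem B.** *Let $d=2$ and let $P$ be insulating. Then $\operatorname{Ch}(P)$ exists, and (a)⇔(c).*

On the lattice this equivalence is Bols's theorem. The continuum case is new, and our proof is independent of his.

A *weight* is an unbounded nondecreasing function $G:[0,\infty)\to[1,\infty)$ with $G(2r)\le C_GG(r)$.

**Theorem C.** *Let $P$ be insulating, in any dimension, and let $G$ be a weight.*

1. *If $\sum_{z\in\mathbb Z^d}G(|z|)^{-1}<\infty$ and $P$ has a $G$-localized Wannier basis, then it has an exponentially localized one.*
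2. *If $\sum_{z\in\mathbb Z^d}G(|z|)^{-1}=\infty$ and $P$ fills space, then $P$ has a $G$-localized Wannier basis. For $d=2$ the filling hypothesis is unnecessary.*

Thus (b) holds for **every** two-dimensional insulating projection, including every Chern insulator. The conjectured implication (b)⇒(c) is therefore false. In every dimension $d\ge2$, the existence of an $s$-localized basis forces an exponentially localized one exactly when $s>d/2$.

Theorems A and B follow from Theorem D in §5, which gives a necessary and sufficient condition in all dimensions.

### 1.4 Method

We start from the Grushin construction of Iftimie and Purice [13, §4], which follows Helffer–Sjöstrand and Gérard–Martinez–Sjöstrand [14]. They border a periodic Hamiltonian with finitely many auxiliary functions supported in each cell, enough to make it coercive on their orthogonal complement. Eliminating that complement gives an exact lattice model without any use of Wannier functions.

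This idea does not need periodicity, and we use it to construct Wannier functions in three steps.

1. A Grushin reduction replaces $P$ by a lattice projection supported where the material is (§3).
2. K-theory decides whether a basis exists after further auxiliary orbitals are added (§5).
3. A second elimination removes all auxiliary orbitals except those on the walls of a tiling. The remaining ones are few enough to be absorbed into $\operatorname{Ran}P$ (§4).

Uniform Roe algebras were applied to topological phases by Kubota [15]. The counting in §4 is in the spirit of comparison arguments for groups of subexponential growth [16].

Theorem C(1) uses the estimate of [10]. Theorem C(2) develops Bourgain's construction of a basis of $L^2(\mathbb R)$ with uniformly bounded time-frequency variances [17]. For the lowest Landau level, the failure of (b)⇒(c) can already be deduced from Bourgain's theorem, a connection that seems to have been overlooked.

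## 2. Local equivalence

Sections 2–4 are valid over $\mathbb R$ as well as over $\mathbb C$.

Call $T$ *exponential* if $\|T_{xy}\|\le Ce^{-c|x-y|}$ for some $C,c>0$. By Schur's test, exponential operators are local. Both classes are closed under sums, products and adjoints. The relation $\sim$ is an equivalence relation on local projections and is additive over finite orthogonal sums.

**Lemma 1.** *Let $P$ be a local projection and $T$ a local operator bounded below on $\operatorname{Ran}P$. There is a local partial isometry from $\operatorname{Ran}P$ onto $T\operatorname{Ran}P$. It is exponential if $P$ and $T$ are. In particular, local projections with $\|P-Q\|<1$ are equivalent.*

*Proof.* We use Löwdin orthogonalization and the Combes–Thomas argument. The operator $\Sigma=PT^*TP+1-P$ is positive, invertible and commutes with $P$. Hence $TP\Sigma^{-1/2}$ is a partial isometry with the stated initial and final spaces. Choose $c>0$ so that $B=1-c\Sigma$ has norm less than $1$. The binomial series in $B$ shows that $\Sigma^{-1/2}$ is local.

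In the exponential case, let $B_a$ have blocks $e^{a\cdot(x-y)}B_{xy}$. Schur's test gives $\|B_a-B\|\to0$ as $a\to0$. So there are $\alpha>0$ and $\theta<1$ with $\|B_a\|\le\theta$ for $|a|\le\alpha$. Since $(B^n)_a=(B_a)^n$, we get $\|(B^n)_{xy}\|\le\theta^ne^{-\alpha|x-y|}$. The series is therefore exponential.

If $\|P-Q\|<1$, then $T=Q$ maps $\operatorname{Ran}P$ isomorphically onto $\operatorname{Ran}Q$. ∎

**Lemma 2.** *Equivalent exponential projections are equivalent through an exponential partial isometry.*

*Proof.* Let $V$ implement $P\sim Q$, and choose $V_0$ of finite range with $\|V-V_0\|<1$. Then $T=QV_0P$ is exponential and $\|T-V\|<1$. So $T$ is an isomorphism from $\operatorname{Ran}P$ to $\operatorname{Ran}Q$, and Lemma 1 applies. ∎

A cell space $\mathcal F$ is *atomic* if $\sup_x\dim\mathcal F_x<\infty$. Its *support* is $\{x:\mathcal F_x\ne0\}$. In equivalences we write $\mathcal F$ for its identity operator. A projection is *free* if it is equivalent to an atomic space.

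A Wannier basis defines an isometry $W:e_j\mapsto w_j$ from an atomic space onto $\operatorname{Ran}P$, with $e_j$ placed in the cell $\gamma_j$. The basis is exponentially localized exactly when $W$ is exponential. By Lemma 2:

> An insulating projection has an exponentially localized Wannier basis if and only if it is free.

We also use two elementary facts about an atomic space $\mathcal F$.

- **(F1)** Moving the vectors of a cellwise orthonormal basis by uniformly bounded distances gives an equivalent atomic space.
- **(F2)** Let $\{\tau\}$ be disjoint sets of uniformly bounded diameter, and let $\mathcal A_\tau\subset\mathcal F_\tau$ be subspaces. Then the projection onto $\bigoplus_\tau\mathcal A_\tau$ is free. To see this, assign an orthonormal basis of each $\mathcal A_\tau$ to a point of $\tau$.

## 3. A Grushin reduction without periodicity

**Proposition 3.** *Let $P\neq0$ be insulating. For sufficiently small $\delta\in(0,1)$, put*
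$$Y=\{y\in\mathbb Z^d:\|P_{yy}\|>\delta\}.$$
*Then $P\sim p$ for an exponential projection $p$ on $\ell^2(Y;\mathbb C^N)$, for some $N$. Moreover, $P$ fills space if and only if $\sup_x\operatorname{dist}(x,Y)<\infty$.*

*Proof.* Let $\Pi=\bigoplus_x\mathbf 1_{(\delta,1]}(P_{xx})$. Its range is atomic with support $Y$, since its rank in the cell $x$ is at most $\delta^{-1}\operatorname{Tr}P_{xx}$. We have
$$\|(1-\Pi)\chi_xP\|^2=\|(1-\Pi)P_{xx}(1-\Pi)\|\le\delta .$$
By (1) and Schur's test,
$$\|(1-\Pi)P\|\le\sum_{z\in\mathbb Z^d}\min\big(\sqrt\delta,\,Ce^{-\beta|z|}\big)\le\tfrac12 \tag{2}$$
for small $\delta$. So $\Pi$ is bounded below on $\operatorname{Ran}P$. Lemma 1 gives an exponential partial isometry $V$ from $\operatorname{Ran}P$ onto $\Pi\operatorname{Ran}P$. Embed $\operatorname{Ran}\Pi$ cell by cell in $\ell^2(Y;\mathbb C^N)$ and set $p=VV^*$.

Finally, $\operatorname{Tr}P_{yy}>\delta$ on $Y$, whereas
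$$\operatorname{Tr}P_{xx}\le N\sum_{y\in Y}\|V_{yx}\|^2\le C'e^{-c\operatorname{dist}(x,Y)} .$$
These two bounds give the last assertion. ∎

By (2), the quadratic form of $1-P$ is at least $\frac34$ on unit vectors in $\ker\Pi$. This is the counterpart of the coercivity estimate in [13, §4]. With $R_-$ the inclusion of $\operatorname{Ran}\Pi$, the Grushin operator
$$\begin{pmatrix}1-P&R_-\\R_-^*&0\end{pmatrix}$$
is invertible, and $\operatorname{Ran}p$ is the kernel of its effective Hamiltonian $E_{-+}$.

## 4. Removing auxiliary orbitals

**Theorem 4 (cancellation).** *Let $d$ be arbitrary. Let $P$ be a local projection with $\|P_{yy}\|>\delta>0$ for all $y$ in a set $Y\subset\mathbb Z^d$. Suppose $P\oplus\mathcal E\sim\mathcal F$, where $\mathcal E,\mathcal F$ are atomic and supported in $Y$. Then $P$ is free.*

For $S\subset Y$ write $S^k=\{y\in Y:\operatorname{dist}(y,S)\le k\}$. Then $(S^k)^l\subset S^{k+l}$ and $|S^k|\le(2k+1)^d|S|$. We need the following growth fact.

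**(G)** *Given $\varepsilon>0$ and an integer $t\ge1$, there is $m=m(d,t,\varepsilon)$, independent of $Y$, such that every finite nonempty $S\subset Y$ satisfies $|S^{k+t}|\le(1+\varepsilon)|S^k|$ for some $0\le k\le m$.*

Otherwise $(1+\varepsilon)^n\le(2nt+1)^d$ for all $n\le m/t$, which is false for large $m$.

**Lemma 5.** *Given $r\ge1$ and $\varepsilon>0$, there are $L$ and a partition of $Y$ into tiles of diameter at most $L$ with the following property. Let the wall $Z$ be the set of points of $Y$ within distance $r$ of a tile other than their own. Then*
$$|Z\cap S|\le\varepsilon|S^L|\qquad\text{for all finite }S\subset Y. \tag{3}$$

*Proof.* Put $\varepsilon'=\varepsilon(2r+1)^{-d}$ and $m=m(d,r,\varepsilon')$, and enumerate $Y$. Suppose $\tau_1,\dots,\tau_{i-1}$ are chosen. Let $Y_i$ be the remaining set and $y_i$ its first point. By (G), applied in $Y_i$, there is $k\le m$ such that
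$$\sigma_i=\{y\in Y_i:|y-y_i|\le k\},\qquad \tau_i=\{y\in Y_i:|y-y_i|\le k+r\}$$
satisfy $|\tau_i\setminus\sigma_i|\le\varepsilon'|\tau_i|$. The $\tau_i$ partition $Y$ and have diameter at most $D=2(m+r)$.

If $y\in\tau_i$ is within $r$ of a later tile, then $y\notin\sigma_i$. Hence every wall point is within $r$ of $Z_0=\bigcup_i(\tau_i\setminus\sigma_i)$. Therefore
$$|Z\cap S|\le(2r+1)^d|Z_0\cap S^r|\le\varepsilon\sum_{\tau_i\cap S^r\ne\emptyset}|\tau_i|\le\varepsilon|S^{r+D}| .$$
Take $L=r+D$. ∎

*Proof of Theorem 4.* We may assume $Y\neq\emptyset$, so $\delta<1$. Let $U:\mathcal H\oplus\mathcal E\to\mathcal F$ be local, with $U^*U=P\oplus1$ and $UU^*=1$. Let $N\ge1$ bound the cell dimensions of $\mathcal E$ and $\mathcal F$. Put $e(S)=\dim\mathcal E_S$ and $f(S)=\dim\mathcal F_S$.

**Step 1: a surplus of dimensions.** For $y\in Y$ choose a unit vector $h_y\in\mathcal H_y$ with $\|Ph_y\|^2>\delta$. Choose $\eta>0$ with $(N+1)\eta^2\le\delta/2$. Choose $\rho$ so that $U$ is within $\eta$ of an operator of range $\rho$.

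Let $S\subset Y$ be finite. A unit vector $u$ in a cell $y\in S$ satisfies
$$\|\chi_{S^\rho}Uu\|^2\ge\|Uu\|^2-\eta^2 .$$
Sum this over the orthonormal family consisting of the $h_y$ and of bases of the $\mathcal E_y$, for $y\in S$. The left side sums to at most $\|\chi_{S^\rho}U\|_{HS}^2=f(S^\rho)$. Thus
$$f(S^\rho)\ge e(S)+\tfrac\delta2|S| . \tag{4}$$

**Step 2: passing to finite range.** The restriction $J=U|_{\mathcal E}$ is an isometry, and $P\sim1-JJ^*$. Choose $R:\mathcal E\to\mathcal F$ of finite range $r\geq1$ so close to $J$ that $R$ is bounded below and
$$\|R(R^*R)^{-1}R^*-JJ^*\|<1 .$$
By Lemma 1, $P\sim q$, where $q$ is the projection onto $\ker R^*$.

**Step 3: eliminating tile interiors.** Apply Lemma 5 with this $r$ and $\varepsilon=\delta/(10N)$. For a tile $\tau$ put $\tau^\circ=\tau\setminus Z$. Since both spaces are supported in $Y$,
$$R\mathcal E_{\tau^\circ}\subset\mathcal F_\tau,\qquad R^*\mathcal F_{\tau^\circ}\subset\mathcal E_\tau .$$
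Define orthogonal subspaces of $\mathcal F_\tau$ by
$$\mathcal A_\tau=\mathcal F_{\tau^\circ}\cap\ker R^*,\qquad \mathcal B_\tau=R\mathcal E_{\tau^\circ}.$$
By rank–nullity,
$$\dim\mathcal A_\tau\ge f(\tau^\circ)-e(\tau). \tag{5}$$

Let $a$ and $b$ project onto $\bigoplus\mathcal A_\tau$ and $\bigoplus\mathcal B_\tau$. By (F2), $c=1-a-b$ is free. Since $a\le q$ and $b\le1-q$, the sum
$$c=(q-a)+(1-q-b)$$
is orthogonal.

The operator $R$ maps $\mathcal E_{Y\setminus Z}$ isomorphically onto $\operatorname{Ran}b$. Eliminating this block leaves the operator $(1-b)R$ on $\mathcal E_Z$. Its range is $\operatorname{Ran}R\ominus\operatorname{Ran}b=\operatorname{Ran}(1-q-b)$. It is bounded below, because $R$ is and
$$\|(1-b)Ru\|=\inf_{v\in\mathcal E_{Y\setminus Z}}\|R(u-v)\| .$$
Lemma 1 gives $1-q-b\sim\mathcal E_Z$. Hence
$$c\sim(q-a)\oplus\mathcal E_Z . \tag{6}$$

**Step 4: absorbing the wall.** Put $t=\rho+2L$ and $m=m(d,t,\varepsilon)$. Let $F\subset Z$ be finite and nonempty. By (G), some $S=F^k$ with $k\le m$ satisfies $|S^t|\le(1+\varepsilon)|S|$.

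Let $S'$ be the union of the tiles meeting $S^\rho$. Then $S^\rho\subset S'$ and $(S')^L\subset S^t$. So $|S'\setminus S|\le\varepsilon|S|$, and (3) gives $|Z\cap S'|\le2\varepsilon|S|$. By (5) and (4),
$$\begin{aligned}
\sum_{\tau\subset S'}\dim\mathcal A_\tau
&\ge f(S')-e(S')-N|Z\cap S'|\\
&\ge f(S^\rho)-e(S)-3N\varepsilon|S|\\
&\ge2N\varepsilon|S|\ \ge\ N|Z\cap S'|\ \ge\ e(F).
\end{aligned} \tag{7}$$
Every tile in this sum is within distance $m+\rho$ of $F$.

Fix orthonormal bases of all $\mathcal E_z$, $z\in Z$, and of all $\mathcal A_\tau$. Join each basis vector of $\mathcal E_z$ to each basis vector of $\mathcal A_\tau$ whenever $\operatorname{dist}(z,\tau)\le m+\rho$. This bipartite graph is locally finite. By (7), every finite set of vertices on the first side has at least as many neighbours as elements. Hall's marriage theorem for locally finite graphs [18] gives a matching that covers the first side.

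The matching defines an isometry of finite range from $\mathcal E_Z$ into $\operatorname{Ran}a$. By (F2), the projection $a'$ onto the span of the unmatched vectors is free. Thus $a\sim\mathcal E_Z\oplus a'$. With (6),
$$P\sim(q-a)\oplus a\sim(q-a)\oplus\mathcal E_Z\oplus a'\sim c\oplus a',$$
and the last projection is free. ∎

## 5. The complete obstruction

### 5.1 A criterion in every dimension

Let $P\ne0$ be insulating, and take $Y$ and $p$ from Proposition 3. Put $Y(n)=\{x\in\mathbb Z^d:\operatorname{dist}(x,Y)\le n\}$. Let $M$ be the group of bounded integer-valued functions on $\mathbb Z^d$ supported in some $Y(n)$. Let $A_0$ be the closure of $\bigcup_n\ell^\infty(Y(n))$ in $\ell^\infty(\mathbb Z^d)$.

The algebra $A_0$ is the closure of a directed union of subalgebras isomorphic to $\mathbb C^k$. By continuity of K-theory, $K_0(A_0)=M$, through the pointwise rank, and $K_1(A_0)=0$.

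The coordinate translations $t_1,\dots,t_d$ preserve $A_0$. Put $A_j=A_{j-1}\rtimes_{t_j}\mathbb Z$. The algebra $\ell^\infty(\mathbb Z^d)\rtimes\mathbb Z^d$ is the uniform Roe algebra $C_u^*$ of all local operators on $\ell^2(\mathbb Z^d)$ [19, Prop. 5.1.3]. Under this identification, $A_d$ is the closure of the increasing union of the unital algebras $\chi_{Y(n)}C_u^*\chi_{Y(n)}$. In particular $p$ is a matrix over $A_d$.

Write $\iota:M\to K_0(A_j)$ for the maps induced by inclusion, and define
$$o(P)=[p]\in K_0(A_d)/\iota M .$$

**Theorem D.** *In every dimension, $P$ has an exponentially localized Wannier basis if and only if $o(P)=0$.*

*Proof.* Suppose $[p]=\iota(f-e)$ with $e,f\in M$ nonnegative. By continuity of $K_0$, this equality already holds over some $\chi_{Y(n)}C_u^*\chi_{Y(n)}$. After adding copies of its unit $\chi_{Y(n)}$ to both sides, we obtain $p\oplus\mathcal E\sim\mathcal F$ with $\mathcal E,\mathcal F$ atomic and supported in $Y(n)$. By (F1) we may take them supported in $Y$. Since $P\sim p$, Theorem 4 shows that $P$ is free.

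Conversely, let $V$ be a local isometry from an atomic space $\mathcal F$ onto $\operatorname{Ran}p$. Choose $V_0$ of some range $n$ with $\|V-V_0\|<1$. Since $V=\chi_YV$, a unit vector $u\in\mathcal F_x$ with $x\notin Y(n)$ would have $\|Vu\|<1$. So $\mathcal F$ is supported in $Y(n)$. Then $V$ is a matrix over $A_d$, and $[p]\in\iota M$. ∎

### 5.2 Computation for $d\le3$

For an abelian group $\Lambda$ with an automorphism $t$, put $\Lambda^t=\ker(1-t)$ and $\Lambda_t=\Lambda/(1-t)\Lambda$.

We use the Pimsner–Voiculescu theorem [20]. For a C\*-algebra $B$ with an automorphism $t$, there are natural exact sequences
$$0\to K_i(B)_t\to K_i(B\rtimes_t\mathbb Z)\xrightarrow{\ \partial\ }K_{1-i}(B)^t\to0,\qquad i=0,1. \tag{8}$$
The first map is induced by inclusion. The map $\partial$ is the connecting map of the Toeplitz extension
$$0\to B\otimes\mathcal K\to\mathcal T\to B\rtimes_t\mathbb Z\to0 .$$
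Here $\mathcal K$ is the algebra of compact operators. The algebra $\mathcal T$ is generated by the elements $b\otimes1$ and $bu\otimes\mathsf s$, where $u$ implements $t$ and $\mathsf s$ is the unilateral shift.

Complex conjugation commutes with translations and fixes $u$ and $\mathsf s$. It therefore acts on each $A_j$ and on each Toeplitz extension. Let $\kappa$ be the induced involution of the K-groups, so that $\kappa[v]=[\bar v]$ for a projection or unitary $v$. It is the identity on $M$. The two connecting maps behave differently under $\kappa$.

- The index map $K_1\to K_0$ sends $[v]$ to $[w(1\oplus0)w^*]-[1\oplus0]$, where $w$ is a unitary lift of $v\oplus v^*$. It **commutes** with $\kappa$.
- The exponential map $K_0\to K_1$ sends $[v]$ to $[e^{2\pi ih}]$, where $h$ is a self-adjoint lift of $v$. It **anticommutes** with $\kappa$, because $\overline{e^{2\pi ih}}=e^{-2\pi i\bar h}$.

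By (8), $K_0(A_1)=\iota M\cong M_{t_1}$ and $K_1(A_1)\cong M^{t_1}$, and $\kappa$ is the identity on both. Applying (8) again gives
$$0\to\iota M\to K_0(A_2)\xrightarrow{\ \partial_2\ }M^{t_1,t_2}\to0,\qquad\partial_2\kappa=-\partial_2, \tag{9}$$
$$0\to(M^{t_1})_{t_2}\to K_1(A_2)\to(M_{t_1})^{t_2}\to0 . \tag{10}$$
The maps in (10) commute with $\kappa$, which is the identity on the two outer groups. When $d=3$, all these maps also commute with $t_3$.

**Lemma 6.** *Let $M'$ be $M$, $M^{t_1}$ or $M^{t_1,t_2}$. Then $(M')_{t_j}$ has no element of order two.*

*Proof.* Suppose $2f=(1-t_j)g$ with $f,g\in M'$. Write $g=g_0+2g_1$ pointwise, with $g_0\in\{0,1\}$. Then $g_0,g_1\in M'$. The function $(1-t_j)g_0$ takes even values in $\{-1,0,1\}$, so it vanishes. Thus $f=(1-t_j)g_1$. ∎

**Proposition 7.** *If $d\le3$, every $\xi\in K_0(A_d)$ with $\kappa\xi=\xi$ lies in $\iota M$.*

*Proof.* For $d=1$ we have $K_0(A_1)=\iota M$. For $d=2$, (9) gives $2\partial_2\xi=0$ in a torsion-free group, so $\xi\in\iota M$.

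Let $d=3$. The class $\eta=\partial\xi\in K_1(A_2)$ satisfies $\kappa\eta=-\eta$. Its image in $M_{t_1}$ under (10) is therefore killed by $2$, and vanishes by Lemma 6. So $\eta\in(M^{t_1})_{t_2}$. On this group $\kappa$ is the identity, so $2\eta=0$, and Lemma 6 gives $\eta=0$.

By (8), $\xi$ is the image of some $\xi'\in K_0(A_2)$. Since $\kappa\xi=\xi$, we have $\xi'-\kappa\xi'\in(1-t_3)K_0(A_2)$. Applying $\partial_2$ gives
$$2\partial_2\xi'\in(1-t_3)M^{t_1,t_2}.$$
By Lemma 6 and the surjectivity of $\partial_2$, there is $\zeta\in K_0(A_2)$ with $\partial_2\xi'=(1-t_3)\partial_2\zeta$. By (9), $\xi'-(1-t_3)\zeta$ lies in $\iota M$. Its image in $K_0(A_3)$ is $\xi$. ∎

### 5.3 Proof of Theorem A and the Corollary

We may assume $P\ne0$. If $P$ is equivalent to an atomic space, conjugating the equivalence shows that $\bar P$ is equivalent to the same space. Hence $P\sim\bar P$.

Conversely, suppose $P\sim\bar P$. Then $p\sim P\sim\bar P\sim\bar p$. A local partial isometry between $p$ and $\bar p$ satisfies $V=\chi_YV\chi_Y$, so it is a matrix over $A_d$. Thus $\kappa[p]=[p]$. Proposition 7 and Theorem D give the basis.

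If an antiunitary $\Theta$ preserves the cells and commutes with $P$, then $\mathcal C\Theta$ is a unitary of range zero that carries $P$ to $\bar P$.

If $P=\bar P$, work in the real Hilbert space of vectors fixed by $\mathcal C$, and with the real forms $A_j^{\mathbb R}$ of the algebras. The real Pimsner–Voiculescu theorem [21, §1.5] gives exact sequences
$$KO_n(A_{j-1}^{\mathbb R})\to KO_n(A_j^{\mathbb R})\to KO_{n-1}(A_{j-1}^{\mathbb R}).$$
We have $KO_0(\mathbb R)=\mathbb Z$ and $KO_n(\mathbb R)=0$ for $n=-1,-2,-3$. By continuity, $KO_0(A_0^{\mathbb R})=M$ and $KO_n(A_0^{\mathbb R})=0$ for those three $n$.

The sequences then give $KO_{-1}(A_1^{\mathbb R})=KO_{-2}(A_1^{\mathbb R})=0$ and $KO_{-1}(A_2^{\mathbb R})=0$. Hence $M\to KO_0(A_d^{\mathbb R})$ is onto for $d\le3$. The first half of the proof of Theorem D now applies over $\mathbb R$ and produces a real basis. ∎

For the Corollary, the spectral projection $P$ is real. The first bound in (1) follows from the Riesz formula and the Combes–Thomas estimate. That estimate says that $\|\chi_x(H-z)^{-1}\chi_y\|$ decays exponentially, uniformly for $z$ in compact subsets of the resolvent set [22].

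The domain of $H$ is $H^2(\mathbb R^d)$, so $(1-\Delta)P$ is bounded. For $d\le3$, the operator $\chi_x(1-\Delta)^{-1}$ is Hilbert–Schmidt with norm independent of $x$. This gives the second bound in (1), so Theorem A applies.

The $w_j$ are uniformly bounded in $H^2$. The pointwise estimate follows from the inequality $\|w\|_\infty\le C\|w\|_{H^2}^{d/4}\|w\|_{L^2}^{1-d/4}$ on each unit cube. ∎

## 6. The Chern marker

On an abstract atomic space, let $X_j$ act on the cell $x$ as multiplication by $x_j$.

**Lemma 8.** *Let $d\ge2$. If $P\sim Q$ are insulating, then $c_L(P)-c_L(Q)=O(1/L)$. In particular $c_L(P)\to0$ if $P$ is free.*

*Proof.* Call $T$ *tame* if $\|T_{xy}\|_{HS}\le Ce^{-c|x-y|}$ for some $C,c>0$. Insulating projections are tame, because
$$\|P_{xy}\|_{HS}^2\le\|P_{xy}\|\,\|\chi_xP\|_{HS}\,\|P\chi_y\|_{HS}.$$
Tameness is preserved by multiplication with exponential operators and by the derivations $D_jT=X_jT-TX_j$.

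Write $A\approx B$ if $\operatorname{Tr}\chi_LA\chi_L-\operatorname{Tr}\chi_LB\chi_L=O(L^{d-1})$. For tame $S,T$,
$$ST\approx TS,\qquad D_j(ST)\approx0 . \tag{11}$$
In the first relation only pairs of cells on opposite sides of the boundary of the box contribute. In the second the trace is exactly zero, since $X_j\chi_L$ is bounded and $\chi_LST\chi_L$ is trace class.

Put $\Omega_P=P[D_1P,D_2P]P$. On exponentially decaying vectors, $\Omega_P=[PX_1P,PX_2P]$. By Lemma 2 there is an exponential $V$ with $V^*V=Q$ and $VV^*=P$. It is tame because $V=VQ$.

We have $V^*X_jV=QX_jQ+a_j$, where $a_j=V^*(D_jV)Q$ is tame and $a_j=Qa_jQ$. Hence
$$\Omega_P\approx V^*\Omega_PV=\Omega_Q+Q(D_1a_2)Q-Q(D_2a_1)Q+[a_1,a_2].$$
The last term is $\approx0$ by (11). For any tame $a=QaQ$, (11) also gives
$$Q(D_ja)Q\approx QD_ja=D_j(Qa)-(D_jQ)a\approx-Q(D_jQ)Qa=0 .$$
So $\Omega_P\approx\Omega_Q$. Finally, $\Omega$ vanishes for the identity of an atomic space. ∎

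Let $P_0$ be the lowest Landau level projection on $L^2(\mathbb R^2)$ for unit magnetic field. It has a Gaussian kernel with diagonal $1/2\pi$, and $[P_0X_1P_0,P_0X_2P_0]=\pm iP_0$. So $P_0$ is insulating, fills space and has $c_L(P_0)=\pm1$. By Lemma 8 it is not free. The same holds for the stack $P_0\otimes1_{\ell^2(\mathbb Z^{d-2})}$ in any dimension $d\ge2$.

*Proof of Theorem B.* Let $P\neq0$. The group $M^{t_1,t_2}$ in (9) consists of the constant functions in $M$.

If $P$ does not fill space, this group is zero by Proposition 3. Then $o(P)=0$, so $P$ is free and $\operatorname{Ch}(P)=0$.

If $P$ fills space, then $A_2=C_u^*$, and (9) identifies $o(P)$ with an integer $n$. Likewise $o(P_0)$ is an integer $n_0$, and $n_0\ne0$ by Theorem D. With $p_0$ the reduction of $P_0$, we have $n_0[p]-n[p_0]\in\iota M$.

Move the negative terms to the other side and add identity matrices. This gives an equivalence between finite direct sums of copies of $P$, copies of $P_0$ and atomic spaces. Since $c_L$ is additive over direct sums, Lemma 8 yields
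$$n_0c_L(P)-nc_L(P_0)\to0 .$$
So $\operatorname{Ch}(P)=\pm n/n_0$ exists, and it vanishes exactly when $o(P)=0$. Theorem D completes the proof. ∎

## 7. Proof of Theorem C

A weight grows at most polynomially and satisfies
$$G(r+r')\le C_G\max\big(G(r),G(r')\big). \tag{12}$$

### 7.1 The convergent case

Let $We_j=w_j$, and let $W_re_j$ be the restriction of $w_j$ to the cells with $|x-\gamma_j|\le r$. For a finitely supported sequence $c$, Cauchy–Schwarz gives
$$\|\chi_x(W-W_r)c\|^2\le\Big(\sum_{j:\,|x-\gamma_j|>r}\frac1{G(|x-\gamma_j|)}\Big)\sum_j|c_j|^2\,G(|x-\gamma_j|)\,\|\chi_xw_j\|^2 .$$
Summing over $x$, we get
$$\|W-W_r\|^2\le C\sum_{|z|>r}G(|z|)^{-1}\to0 .$$
So $W$ is local and $P$ is free. ∎

### 7.2 The divergent case

If $d=2$ and $P$ does not fill space, then $P$ is free by §6, and its exponentially localized basis is $G$-localized. So assume that $P$ fills space. We build a sparse, exponentially localized orthonormal system. We then complete it by spreading each missing vector thinly over many distant members.

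**Step 1: a sparse system.** By Proposition 3, every point is within a fixed distance $\rho$ of $Y$. Let $\Gamma=\ell\mathbb Z^d$. For each $\gamma\in\Gamma$, choose a unit vector $h_\gamma$ in a cell within $\rho$ of $\gamma$, with $\|Ph_\gamma\|^2>\delta$.

For large $\ell$, the off-diagonal absolute row sums of the Gram matrix $\langle h_\gamma,Ph_{\gamma'}\rangle$ are below $\delta/2$. The exponential operator $e_\gamma\mapsto Ph_\gamma$ is then bounded below. Lemma 1 gives an exponential isometry $\Psi:\ell^2(\Gamma)\to\operatorname{Ran}P$. Put $\psi_\gamma=\Psi e_\gamma$.

The projection $Q=P-\Psi\Psi^*$ is exponential. Apply Gram–Schmidt to the images under $Q$ of a cellwise basis of $\mathcal H$. This gives an orthonormal basis $\phi_1,\phi_2,\dots$ of $\operatorname{Ran}Q$, possibly finite or empty. Each $\phi_i$ decays exponentially, though not uniformly in $i$.

**Step 2: dyadic shells.** For $k\ge1$ put
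$$r_k=2^k\ell,\qquad S_k=\{\gamma\in\Gamma:r_k/2\le|\gamma|<r_k\},\qquad v_k=|S_k|^{-1/2}\sum_{\gamma\in S_k}\psi_\gamma .$$
Then $|S_k|\ge2^{kd}$, and the $v_k$ and $\phi_i$ together are orthonormal.

Write $\|u\|_G^2=\sum_xG(|x|)\|\chi_xu\|^2$. Since $G$ is unbounded, we can choose a nondecreasing sequence $n(k)\ge0$ that exhausts the $\phi_i$ and satisfies $\sum_{i\le n(k)}\|\phi_i\|_G^2\le G(r_k)$. Put
$$\mathcal L_k=\operatorname{span}(v_1,\dots,v_k,\phi_1,\dots,\phi_{n(k)}),\qquad \mathcal L=\overline{\textstyle\bigcup_k\mathcal L_k}.$$
Note that $v_{k+1}\perp\mathcal L_k$. By (12) and Schur's test, $\|\Psi c\|_G\le C\|c\|_G$. Therefore
$$\|u\|_G^2\le C\,G(r_k)\,\|u\|^2\qquad(u\in\mathcal L_k), \tag{13}$$
with $C$ independent of $k$.

Put $\theta_k^2=\min\big(\tfrac12,\,2^{kd}/G(r_k)\big)$. The points with $r_k\le|z|<r_{k+1}$ contribute at most $C2^{kd}/G(r_k)$ to $\sum_zG(|z|)^{-1}$. Hence $\sum_k\theta_k^2=\infty$.

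**Step 3: small rotations.** We construct an orthonormal basis $(u_k)$ of $\mathcal L$ with
$$u_k\in\mathcal L_k,\qquad\|u_k-v_k\|^2\le2\theta_k^2 . \tag{14}$$
Let $g_1,g_2,\dots$ be a sequence in which each $v_i$ and each $\phi_i$ occurs infinitely often. We proceed in stages, with $k$ always denoting the number of vectors chosen so far.

At stage $n$, first set $u_{k+1}=v_{k+1}$, and repeat this until $g_n\in\mathcal L_k$. Let $g\in\mathcal L_k$ be the component of $g_n$ orthogonal to $u_1,\dots,u_k$. While $\|g\|>1/n$, set
$$u_{k+1}=\sqrt{1-\theta_{k+1}^2}\;v_{k+1}+\theta_{k+1}\frac g{\|g\|},$$
and then update $k$ and $g$.

Each new vector has norm one, is orthogonal to its predecessors and satisfies (14). Each update multiplies $\|g\|^2$ by $1-\theta_{k+1}^2$. Since $\sum\theta_k^2=\infty$, the stage ends after finitely many steps.

At its end, $g_n$ is within $1/n$ of the span of the chosen vectors. Every $v_i$ and $\phi_i$ therefore lies in the closed span of the $u_k$, which is thus $\mathcal L$.

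**Step 4: the basis.** Let $\mathcal N$ be the orthogonal complement of the $v_k$ in $\operatorname{Ran}\Psi$. Then $\operatorname{Ran}P=\mathcal N\oplus\mathcal L$. The map that fixes $\mathcal N$ and sends $v_k$ to $u_k$ is a unitary from $\operatorname{Ran}\Psi$ onto $\operatorname{Ran}P$. It sends $(\psi_\gamma)$ to the orthonormal basis
$$w_0=\psi_0,\qquad w_\gamma=\psi_\gamma+|S_k|^{-1/2}(u_k-v_k)\quad(\gamma\in S_k).$$
For $\gamma\in S_k$, (12) gives $G(|x-\gamma|)\le C_G\big(G(|x|)+G(r_k)\big)$. By (13) and (14),
$$\sum_xG(|x-\gamma|)\,\|\chi_x(w_\gamma-\psi_\gamma)\|^2\le\frac{C\,G(r_k)\,\theta_k^2}{|S_k|}\le C .$$
The $\psi_\gamma$ are uniformly exponentially localized. Hence $(w_\gamma)$ is a $G$-localized Wannier basis. ∎

The centres of this basis form a lattice and have multiplicity one. So the failure of (b)⇒(c) does not depend on which regularity condition is imposed on the centres. Applying the construction to the stacked Landau projections of §6 shows that, for every $d\ge2$, the implication in Theorem C(1) fails for every weight with a divergent sum.
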